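\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mthm*}{Main Theorem}
\newtheorem*{cthm*}{Cubulation Theorem}
\newtheorem*{obs*}{Observation}
\newtheorem*{sum*}{Summary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{prob}{Problem}
\newtheorem*{qn*}{Question}

\renewcommand{\thesubsection}{\arabic{subsection}}
\newcommand{\nonumsec}[1]{\section*{#1}\addcontentsline{toc}{section}{#1}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}

\title{The geometry and incoherence of free-by-free\\ and surface-by-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
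We prove that every extension of a nonelementary torsion-free word-hyperbolic group by a nonabelian free group is incoherent. In particular, all groups $F_m\rtimes F_n$ with $m,n\ge2$ are incoherent, as are the fundamental groups of all bundles whose base and fiber are closed hyperbolic surfaces. This answers questions of Wise and Hillman. The proof has two parts:

1) For a pseudo-Anosov or an atoroidal fully irreducible automorphism, we find a finite cover of the fiber in which lifts of a splitting and lifts of its image under a large power shield each other.

2) We assemble these covers into a quasiconvex codimension-one subgroup. It follows that suitable powers of any finite independent set of such automorphisms define a virtually compact special extension, and we deduce incoherence from this.
\end{abstract}

\section*{Overview}

A group is {\bf coherent} if its finitely generated subgroups are finitely presented. Mapping tori give two basic families of coherent groups: those of surface homeomorphisms, by Scott \cite{Sco73}, and those of injective free group endomorphisms, by Feighn--Handel \cite{FH99}. Mutanguha \cite{Mut21} showed that groups in the second family are word-hyperbolic exactly when they have no Baumslag--Solitar subgroups, and he proposed cubulation and virtual fibering as the next problems. This paper is about what happens to coherence and cubulation when there is more than one stable letter.

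\begin{qn*}[Wise {\cite{Wis20}}, Hillman {\cite{Hil15}}; see {\cite{KW22}}]
Is $F_m\rtimes F_n$ incoherent whenever $m,n\ge2$? Is the fundamental group of a bundle incoherent whenever its base and fiber are closed hyperbolic surfaces?
\end{qn*}

We answer both questions in the affirmative.

\begin{mthm*}
Let $N$ be a nonelementary torsion-free word-hyperbolic group that is normal in a group $G$. If $G/N$ contains a nonabelian free group, then $G$ is incoherent.
\end{mthm*}

Together with \cite{FH99}, this shows that $F_m\rtimes F_n$ is coherent if and only if $\min(m,n)\le1$.

Kropholler--Walsh \cite{KW22} and Friedl--Vidussi \cite{FV21} showed how an invariant class in the first cohomology of the fiber leads to incoherence. In this way, Kropholler--Walsh settled the case $m=2$. They also found free-by-free groups in which no finite index subgroup has such a class. More recently, Fisher--Linton--S\'anchez-Peralta \cite{FLS26} characterized coherence among virtually RFRS groups of cohomological dimension two, which covers the free-by-free groups that are known to be virtually special. A proof for all free and surface fibers was announced in \cite{KVW20}. To our knowledge it was withdrawn, and the question has remained open.

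Our invariant class comes from cubulating a subgroup of {\it infinite} index. Automorphisms of a group $F$ are {\bf independent} if no two of them generate a virtually cyclic subgroup of $\Out(F)$.

\begin{cthm*}
Let $\phi_1,\dots,\phi_r$ be independent automorphisms of $F$. Suppose either that $F$ is free of finite rank and the $\phi_i$ are atoroidal and fully irreducible, or that $F$ is the fundamental group of a closed orientable hyperbolic surface and the $\phi_i$ are pseudo-Anosov. There is an integer $k_0\ge1$ such that
\[ \langle\, F,t_1,\dots,t_r \mid t_ift_i^{-1}=\phi_i^k(f),\ f\in F,\ 1\le i\le r\,\rangle \]
is word-hyperbolic and virtually compact special for every positive multiple $k$ of $k_0$.
\end{cthm*}

These are the standard examples of hyperbolic extensions, due to Mosher \cite{Mos97} and Bestvina--Feighn--Handel \cite{BFH97}. For $r=1$, cubulations were constructed by Dufour \cite{Duf12} and Hagen--Wise \cite{HW16}. For $r\ge2$, Manning, Mj, and Sageev \cite{MMS} cubulated surface-by-free groups that satisfy a condition on large subsurface projections. We need no condition beyond independence.

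The main work is the construction of one quasiconvex codimension-one subgroup. It is made of horizontal pieces joined by vertical ones, like the surfaces of Cooper--Long--Reid \cite{CLR94}, Masters \cite{Mas06}, and \cite{Duf12,MMS}; we borrow the word {\it tread} from the last of these. The new ingredient is Proposition~\ref{treads}. It produces treads that look arbitrarily thin from each of their boundary components, so that any number of them can be attached along one component. One such subgroup turns out to be enough, by theorems of Wise \cite{Wis21} and Groves--Manning \cite{GM23}, the latter of which rests on Agol's theorem \cite{Ago13}.

The first part of the paper (Sections~\ref{secFlat}--\ref{secTreads}) deals with one automorphism at a time and uses limit trees, bounded cancellation, and subgroup separability. The second part (Sections~\ref{secFlows}--\ref{secInc}) combines the automorphisms using coarse hyperbolic geometry. The prologue is motivation and contains no step of the proof.

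\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\nonumsec{Prologue}

The oldest incoherent example is $F(a,b)\times F(s,t)$. The homomorphism to $\mathbb Z$ that sends all four generators to $1$ has a finitely generated kernel that is not finitely presented. What makes this work is that a nonzero homomorphism $F(a,b)\to\mathbb Z$ is preserved by both $s$ and $t$. Now let a free group $Q$ act on $F_m$ through a surjection $Q\to\Aut(F_m)$, with $m$ large. Then no such homomorphism exists, even after passing to finite index subgroups \cite{KW22}. So we must shrink $Q$ drastically, and the obvious attempt is a subgroup $\langle s^k,t^k\rangle$.

Suppose $s$ is a pseudo-Anosov map of a surface, $c$ is a simple closed curve, and $k$ is large. Seen from $c$, the curve $s^k(c)$ is very long and nearly parallel to an invariant foliation of $s$. We look for a finite cover in which a lift of $c$ is disjoint from a lift of $s^k(c)$, and in which almost every ray leaving the first lift soon runs into the second. Cut the cover along both lifts. Near $c$, the resulting pieces consist of narrow bands that follow the foliation. We ask for the same picture near $s^k(c)$, with the other foliation.

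Doing this for $s^{\pm1}$ and $t^{\pm1}$ gives four pieces whose bands leave $c$ along four different foliations. They can therefore be glued along $c$ without creating shortcuts. Repeating the gluing at every boundary curve produces a quasiconvex tree of pieces that separates the extension. The pieces may be enormous, but we never need to control them away from their boundaries.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\nonumsec{Definitions and conventions}

Until Section~\ref{secInc}, $F$ is a nonabelian free group of finite rank or the fundamental group of a closed orientable hyperbolic surface, and $Q$ is a free group with basis $s_1,\dots,s_r$. We call $E=F\rtimes Q$ {\bf tame} if it is word-hyperbolic and every finitely generated infinite index subgroup of $F$ is quasiconvex in $E$. We assume that $E$ is tame. An infinite quasiconvex subgroup has finite index in its normalizer, so each $s_i$ acts on $F$ as an atoroidal fully irreducible or pseudo-Anosov automorphism. A {\bf direction} is an element $z\in\{s_1^{\pm1},\dots,s_r^{\pm1}\}$, and $\bar z=z^{-1}$.
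\medskip

Let $Z$ be the Cayley tree of a basis of $F$ or the hyperbolic plane, with metric $d_Z$. Let $X$ be the universal cover of a graph of spaces for $E$ with one vertex space $F\backslash Z$ and $r$ mapping cylinders. It projects to the Cayley tree of $Q$, and the {\bf fiber} over $v\in Q$ is the copy $Z_v=vZ$ of $Z$. Give $X$ an $E$-invariant proper geodesic metric $d$ with $d\le d_Z$ on $Z$, and let its triangles be $\delta$-slim. Segments, convexity, and neighborhoods $N_n(\cdot)$ in a fiber refer to the fiber's own metric. As $F$ acts geometrically on every fiber, all fibers have boundary $\partial F$. A {\bf line} $\gamma$ is a pair of distinct points of $\partial F$, and it is realized by a geodesic $\gamma_v\subset Z_v$ for every $v$.

Choose $\kappa_0$ so that the realizations of a line in adjacent fibers are at Hausdorff distance at most $\kappa_0$ in $X$. Let $B\subset Z_v$ be closed and convex. Its {\bf flow} to an adjacent fiber is the closed convex hull of the points of that fiber within $d$-distance $\kappa_0$ of $B$. Quasi-isometries preserve quasiconvexity, so the flow is at Hausdorff distance at most $\kappa$ from $B$, for some $\kappa\ge\kappa_0$ independent of $B$. Iterating along geodesics of $Q$ defines the flow of $B$ to any fiber. A {\bf section} over a geodesic of $Q$ is a choice of a point in each fiber over it, with consecutive points at most $\kappa$ apart. It is {\bf tight} if they are at most $\kappa_0$ apart. Note that:
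\begin{itemize}
\item every point in a flow of $B$ is joined to $B$ by a section;
\item a tight section that starts in $B$ stays in the flows of $B$;
\item every point of $\gamma_v$ extends to a tight section along the realizations of $\gamma$, over any geodesic through $v$.
\end{itemize}

We use two consequences of the hyperbolicity of $X$.

{\bf Flaring} \cite[Proposition~5.8]{MS12}. There are $j_0$ and $R_0$ with the following property. Suppose two sections over a geodesic of length $2j$, with $j$ a positive multiple of $j_0$, are at distance $\ell\ge R_0$ in the middle fiber. Then they are at distance at least $2\ell$ in one of the two end fibers.

{\bf Cannon--Thurston map} \cite{Mit98}. The inclusion $Z\to X$ extends continuously to an equivariant map $\iota:\partial F\to\partial X$. For every $M$ there is an $n$ such that, if a segment or ray of $Z$ avoids $N_n(x)$, then the geodesics of $X$ with the same endpoints avoid the $M$-ball about $x$. Note that $\iota$ is nonconstant on every nonempty open set, as such a set contains both fixed points of some nontrivial element of $F$.
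\medskip

Each direction $z$ has a {\bf limit tree} $Y_z$. This is an $\mathbb R$-tree on which $F\rtimes\langle z\rangle$ acts by homotheties, with $F$ acting freely by isometries and $z$ scaling distances by $\lambda_z^{-1}<1$. Choose an $F$-equivariant Lipschitz map $\rho_z:Z\to Y_z$ and extend it equivariantly to all the fibers $Z_{z^j}$, $j\in\mathbb Z$. Write $|x-y|_z$ for the distance between $\rho_z(x)$ and $\rho_z(y)$. There is a constant $\beta\ge1$ such that, for all directions $z$:
\begin{enumerate}
\item[(T1)] $|x-y|_z\le\beta\, d_Z(x,y)$ for $x,y\in Z$;
\item[(T2)] $\rho_z([x,y])$ lies in the $\beta$-neighborhood of $[\rho_z(x),\rho_z(y)]$ for $x,y\in Z$;
\item[(T3)] $d_Z(x,y)\le\beta\,(|x-y|_z+|x-y|_{\bar z}+1)$ for $x,y\in Z$;
\item[(T4)] $|x-y|_z\le\beta\lambda_z^{-i}$ if $x\in Z_{z^i}$ and $y\in Z_{z^j}$ lie on a section and $i\le j$.
\end{enumerate}
For a surface, $Y_z$ and $Y_{\bar z}$ are dual to the invariant foliations, and (T2) and (T3) follow by comparing $Z$ with the singular flat metric. For a free group they are the attracting and repelling trees. There (T2) is bounded cancellation \cite{BFH97,GJLL98}, and (T3) follows from the theorem of Kapovich--Lustig \cite{KL10} that the sum of the two translation length functions is comparable to cyclically reduced length. Finally, (T4) follows from cocompactness by summing a geometric series.

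A segment $[x,y]\subset Z$ is {\bf $\boldsymbol{(z,b)}$-flat} if $|x-y|_z\le b$. A segment in $Z_{z^j}$, $j\in\mathbb Z$, is $(z,b)$-flat if its $z^{-j}$-translate is. By (T2), subsegments of a $(z,b)$-flat segment are $(z,b+2\beta)$-flat.
\medskip

Let $L\subset Z$ be the midpoint of an edge or a lift of a simple closed geodesic, and fix $o\in L$. The stabilizer $C\le F$ of $L$ is trivial or infinite cyclic. The two components of $Z\setminus L$ determine two disjoint open subsets of $\partial F$. We call this pair $w$. A {\bf wall} is a translate $gw$ with $g\in E$, and its two open sets are its {\bf sides}. We index walls by the cosets $gC$. A line {\bf crosses} a wall if it has an end in each side. Two walls are {\bf nested} if they are different pairs and a side of one is disjoint from a side of the other. These two sides are then said to {\bf face away} from the other wall. Among pairwise nested walls, $\omega$ lies {\bf between} $\omega_1$ and $\omega_2$ if one side of $\omega$ contains a side of $\omega_1$ and the other contains a side of $\omega_2$.

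A closed convex subset of a fiber {\bf carries} a wall if it meets every line that crosses the wall. So $gL$ and all of its flows carry $gw$. In the plane, a carrier contains the geodesic that bounds the two sides. In a tree, each complementary component of a carrier has all its ends in one side. In both cases we get the following.

\begin{obs*}
Let $B,B_1,B_2$ be carriers, in one fiber, of walls $\omega,\omega_1,\omega_2$. If $B$ is at distance more than $1$ from $B_1$, then $\omega$ and $\omega_1$ are nested. If $B$ is at distance more than $1$ from $B_1\cup B_2$ and $B_1$ meets $B_2$, then $\omega$ does not lie between $\omega_1$ and $\omega_2$.
\end{obs*}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\nonumsec{Dynamics of one automorphism}
\subsection{Flat segments}\label{secFlat}

Long flat segments shrink when pushed in their direction.

\begin{lem}\label{shrink}
Let $b,\epsilon>0$. For every large $j$ there is an $R$ with the following property. If $[x,y]\subset Z$ is $(z,b)$-flat and has length $\ell\ge R$, then sections over $[1,z^j]$ starting at $x$ and $y$ end at most $\epsilon\ell$ apart in $Z_{z^j}$.
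\end{lem}
\begin{proof}
Let the sections end at $x'$ and $y'$. By (T1) and (T4), we have $|x'-y'|_z\le b+2\beta$ and $|x'-y'|_{\bar z}\le\beta\ell+2\beta\lambda_{\bar z}^{\,j}$. Translate by $z^{-j}$ and apply (T3). The distance from $x'$ to $y'$ is at most
\[ \beta\left(\lambda_z^{\,j}(b+2\beta)+\beta\lambda_{\bar z}^{-j}\ell+2\beta+1\right). \]
Choose $j$ with $\beta^2\lambda_{\bar z}^{-j}\le\epsilon/2$ and then take $R$ large.
\end{proof}

\begin{cor}\label{cross}
For every $b$ there is an $R$ such that a $(z,b)$-flat segment of $Z$ with length at least $R$
\begin{enumerate}
\item passes from one side of $fL$ to the other, for some $f\in F$; and
\item is not $(u,b)$-flat for any direction $u\ne z$.
\end{enumerate}
\end{cor}
\begin{proof}
The closures of the components of $Z\setminus FL$ are convex and fall into finitely many orbits. Each is cocompact under a finitely generated infinite index subgroup of $F$. By tameness, they are uniformly quasi-isometrically embedded in $X$. On the other hand, the endpoints of a long flat segment of length $\ell$ are at most $2\kappa j+\epsilon\ell$ apart in $X$, by Lemma~\ref{shrink}. A small $\epsilon$ gives (1). If (2) failed, then Lemma~\ref{shrink} with $\epsilon=1$ would contradict flaring over the geodesic $[z^j,u^j]$.
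\end{proof}

Conversely, pushing a neighborhood of $L$ far in one direction makes it flat for the opposite direction.

\begin{lem}\label{flatflow}
Given $n$ and $R$, the following holds for all large $j$. Every segment of length at most $R$ in the flow of $N_n(L)$ to $Z_{z^j}$ is $(\bar z,3\beta)$-flat.
\end{lem}
\begin{proof}
Join the endpoints $x,y$ by sections to points $x_0,y_0\in N_n(L)$. For large $j$ we have $|x_0-y_0|_z\le2\beta+\beta R\lambda_z^{-j}\le3\beta$. The group $C$ acts cocompactly on $N_n(L)$, and it is trivial or generated by a loxodromic isometry of $Y_z$. So $d_Z(x_0,y_0)\le c$ for a constant $c$ depending only on $n$. Therefore $\lambda_{\bar z}^{-j}|x-y|_{\bar z}\le\beta c\lambda_{\bar z}^{-j}+2\beta$, which is at most $3\beta$ for large $j$.
\end{proof}

\subsection{Thin nested families}\label{secTreads}

Fix $b\ge100\beta$ so large that, for every direction $z$ and every $x\in L$, there is $c\in C$ with $|x-co|_z\le b$. Set
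\[ \Sigma_z=\{\,x\in Z : |x-o|_z\le3b\,\} \]
and let $B_z$ be the closed convex hull of $C\Sigma_z$. Thus $B_z$ contains every $x\in Z$ such that $|x-x'|_z\le2b$ for some $x'\in L$. Each $\xi\in\partial F\setminus\partial L$ is the end of a unique ray that starts on $L$ and is perpendicular to it; in a tree, every ray from $L$ counts as perpendicular. Let $\Theta_z(n)$ be the set of those $\xi$ whose ray stays in $B_z$ up to time $n$.

Given parameters $n,n',k$, a wall $gw$ with $g\in F\cup Fz^k$ is {\bf $\boldsymbol z$-thin} if one of the following holds:
\begin{enumerate}
\item[(a)] a side of $gw$ is contained in $\Theta_z(n)$ and, if $g\in F$, then $d_Z(gL,L)>n$;
\item[(b)] $g\in Fz^k$ and $gL$ is within distance $n'$ of the flow of $B_z$ to $Z_{z^k}$.
\end{enumerate}
This property is invariant under $C$. Two members of a pairwise nested family of walls are {\bf adjacent} if no member lies between them. The next proposition is the main technical result of the paper.

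\begin{prop}\label{treads}
Let $s$ be a direction. For every large $n$ there is an $n'$ such that, for all large $k$, there are a finite index subgroup $F'\le F$ and an element $h\in Fs^k$ with these properties:
\begin{enumerate}
\item $F'$ contains $C$ and $hCh^{-1}$;
\item the walls $gw$, for $gC\subset F'\cup F'h$, are pairwise nested;
\item if a member $gw$ of this family is adjacent to $w$, then $gw$ is $s$-thin;
\item if a member $hgw$ is adjacent to $hw$, then $gw$ is $\bar s$-thin.
\end{enumerate}
\end{prop}

Call $gw$ {\bf white} if $g\in F$ and {\bf black} if $g\in Fs^k$. The plan is as follows. Up to $C$, there are finitely many places where a ray from $L$ can leave $B_s$ by time $n$. A black wall looks like a point in $Y_s$, so one black wall can block each of these places. Symmetrically, finitely many white walls block the exits from a black wall. We put these finitely many pairs of walls in general position, so that they generate a tree of nested walls. Subgroup separability then gives $F'$.

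\begin{proof}
Throughout, $z$ denotes either $s$ or $\bar s$, and $k$ is large compared to all the other choices.
\medskip

{\it Step 1: exits.} Choose a finite subset of $N_n(L)$ whose $C$-orbit is $1$-dense in $N_n(L)$. Write $\bar x$ for the projection of $x$ to $L$. A point $x$ of the finite set is a {\bf $\boldsymbol z$-exit} if $|x-\bar x|_z\ge b$. Exits of both kinds exist once $n$ is large. Let $N$ be the number of $s$-exits plus the number of $\bar s$-exits. Let $O(x)$ be the set of ends of the perpendicular rays from $L$ that pass within distance $1$ of $x$. By (T1),
\begin{equation}\label{cover}
\partial F\setminus\partial L\ \subset\ \Theta_z(n)\ \cup \bigcup_{z\text{-exits } x} C\cdot O(x).
\end{equation}

For each $z$-exit $x$, choose a line $\gamma$ whose realization in $Z$ contains $[\bar x,x]$. Also choose a point $p\in[\rho_z(\bar x),\rho_z(x)]$ whose distance from $\rho_z(\bar x)$ is between $b/2$ and $b/2+1$. Do this so that different $z$-exits get points $p$ in different $C$-orbits.

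Let $D_1$ be the closed half-space bounded by $L$ that does not contain $x$, and let $D_2\subset Z$ be the convex hull of $x$ and $O(x)$. Segments from $D_1$ to $x$ pass within $1$ of $\bar x$, and segments from $\bar x$ to $D_2$ pass within $2$ of $x$. So (T1) and (T2) imply that
\begin{equation}\label{far}
\rho_z(D_1\cup D_2)\text{ is at distance at least }40\beta\text{ from }p.
\end{equation}
Note that the realization of $\gamma$ in $Z$ lies in $D_1\cup[\bar x,x]\cup D_2$.
\medskip

{\it Step 2: blocking an exit.} Let $R_1$ be the constant of Corollary~\ref{cross} for the flatness bound $3\beta$, and set $n'=n+N(R_1+1)+2$. Fix a $z$-exit $x$. Tight sections along $\gamma$ from $\bar x$ and $x$ end at points of $\gamma_{z^k}$ whose $\rho_z$-images are separated by $p$, by (T4). So some $y_k\in\gamma_{z^k}$ has $\rho_z(y_k)=p$. Extend it to a tight section $y_0,\dots,y_k$ along $\gamma$.

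Let $\sigma\subset\gamma_{z^k}$ be a segment of length $N(R_1+1)$ containing $y_k$. Its $\rho_z$-image is within $1$ of $p$. By (T4) and \eqref{far}, every tight section along $\gamma$ from a point of $\sigma$ to $Z$ ends in $[\bar x,x]$. As $[\bar x,x]$ has length at most $n$, it follows from (T1) and (T4) that all subsegments of $\sigma$ are $(\bar z,3\beta)$-flat. By Corollary~\ref{cross}, $\sigma$ passes through $N$ different translates $g_1L,\dots,g_NL$ with $g_i\in Fz^k$, and $\gamma$ crosses the walls $g_iw$. We call these walls the {\bf candidates} for $x$.

\begin{claim}[Blocking]
Each candidate $gw$ is nested with $w$, and the closure of its side facing away from $w$ contains $O(x)$. Moreover, $gw$ is $z$-thin and $g^{-1}w$ is $\bar z$-thin.
\end{claim}

Let $B$ be the flow of $gL$ to $Z$. A tight section along $\gamma$ from $\sigma\cap gL$ ends at a point $q\in B\cap[\bar x,x]$, and $\rho_z(q)$ is within $\beta+1$ of $p$. Suppose some $q'\in B$ is within distance $1$ of $D_i$. Since $D_i$ is convex and within distance $n$ of $q$, some $q''\in[q,q']$ is within $n+3$ of $q$ and within $3$ of $D_i$. Lemma~\ref{flatflow}, translated by $g$, gives $|q-q''|_z\le3\beta$. This contradicts \eqref{far}.

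So $B$ is at distance more than $1$ from $D_1$ and from $D_2$. As $L\subset D_1$, the walls $w$ and $gw$ are nested. No line contained in $D_i$ crosses $gw$, whereas $\gamma$ crosses $gw$ and has one end in each $\partial D_i$. This proves the first sentence of the claim.

We have $|y_0-\bar x|_z\le2b$, so $y_0\in B_z$ and $y_k$ lies in the flow of $B_z$. Since $y_k$ is within $n'$ of $gL$, the wall $gw$ satisfies (b). Similarly, $g^{-1}y_k$ is joined to $L$ by a $(\bar z,3\beta)$-flat segment and hence lies in $B_{\bar z}$. So $g^{-1}y_0$ lies in the flow of $B_{\bar z}$, and it is within $n$ of $g^{-1}L$. The claim follows.
\medskip

{\it Step 3: general position.} Set $m=\lfloor k/2\rfloor$. The {\bf body} of a white or black wall $gw$ is the flow of $gN_{n'}(L)$ to the middle fiber $Z_{s^m}$. It carries $gw$ and is cocompact under $gCg^{-1}$. A {\bf spoke} consists of a white wall, a black wall, and a point that lies in both bodies. An $s$-exit and a candidate $gw$ determine the spoke $(w,gw,y_m)$. An $\bar s$-exit and a candidate $gw$ determine the spoke $s^k\cdot(gw,w,y_{k-m})$.

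\begin{claim}[General position]
Given $R$, for all large $k$ we can choose one candidate for each exit so that the following holds. Any two different $F$-translates of the $N$ resulting spokes that share a wall have points at least $R$ apart.
\end{claim}

Suppose a spoke with point $y$ has $gw$ as one of its walls. Its {\it position} on that wall is the orbit $C\rho_u(g^{-1}y)\subset Y_u$, where $u=s$ if the wall is white and $u=\bar s$ if it is black. By (T1), a distance $\epsilon$ in $Y_u$ forces a distance at least $\epsilon\lambda_u^m/\beta$ in the middle fiber. Nontrivial elements of $C$ move all points of $Y_u$ a definite amount. So it is enough to make the positions on walls of the same color pairwise $\epsilon$-separated, for some $\epsilon>0$ independent of $k$.

The spoke of a $z$-exit has one position that does not depend on the candidate, and this is within $\beta\lambda_z^{-m}$ of $Cp$. These positions are uniformly separated, by the choice of the points $p$. Its other position is $Ca_i$, where $a_i=\rho_{\bar z}(g_i^{-1}y_j)$ and $j$ is $m$ or $k-m$. Choose each $g_i$ in its coset so that $g_io$ is within $n'+\mathrm{diam}(C\backslash L)$ of $y_k$. By (T4), the points $a_i$ lie in a bounded set independent of $k$. For $i\ne i'$ we have $a_i=fa_{i'}$, where $f=g_i^{-1}g_{i'}$ lies in a finite subset of $F\setminus C$ independent of $k$. The distance from $a_i$ to $ca_{i'}$ is at least $1$ for all $c\in C$ outside a fixed finite set. For the remaining $c$, it is at least the translation length of $c^{-1}f$, which is positive because $F$ acts freely.

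Thus the $N$ candidates for an exit offer $N$ uniformly separated positions. Each of the at most $N-1$ other positions on that color is near at most one of them. Choosing the candidates one at a time proves the claim.
\medskip

{\it Step 4: the family.} By Lemma~\ref{flatflow}, segments of length at most $20\beta^2$ are $(\bar s,3\beta)$-flat in a white body and $(s,3\beta)$-flat in a black body. By (T1), (T3), and convexity, the $2$-neighborhoods of a white body and a black body meet in a set of diameter at most $20\beta^2$. Apply the last claim with $R$ large compared to this bound.

Translate the $N$ chosen spokes so that their white wall is $w$. Let $hw$ be the black wall of one of them, and write the black wall of each in the form $fhw$ with $f\in F$. Let $K\le F$ be generated by $C$, $hCh^{-1}$, and these elements $f$. Then $K$ is the image of the fundamental group of a graph of groups with two vertex groups, $C$ and $hCh^{-1}$, and a trivial edge group for each spoke. The vertices of the Bass--Serre tree map onto the walls in $Kw\cup Khw$. The edges at a vertex map to different translates of the spokes.

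Say that two walls are {\bf close} if their bodies are at distance at most $1$. Consider a reduced path with at least two edges in the Bass--Serre tree. Join any point of its first body to any point of its last body by a broken geodesic through the points of its spokes. The pieces lie alternately in white and black bodies, so consecutive pieces have overlap bounded in terms of $\beta$. All pieces but the first and last have length at least $R$. By the local-to-global principle, the endpoints are more than $1$ apart. Hence two different walls in $Kw\cup Khw$ are close only if they belong to a translate of a chosen spoke.

For $\omega,\omega'\in\{w,hw\}$, the elements $f\in F$ with $f\omega'$ close to $\omega$ form finitely many double cosets of the two stabilizers. Each double coset is contained in $K$ or disjoint from it. Finitely generated subgroups of $F$ are separable \cite{Hal49,Sco78}, so some finite index subgroup $F'\ge K$ misses all the double cosets of the second kind. Now any two different close walls in $F'w\cup F'hw$ belong to a translate of a chosen spoke. They therefore have different colors, and they are nested by the blocking claim. Walls that are not close are nested by the observation. This proves (1) and (2).
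\medskip

{\it Step 5: thinness.} Let $gw$ be adjacent to $w$. If the two are close, then $gw$ is $s$-thin by the blocking claim, whichever kind of exit produced the spoke. Suppose they are not close. If $g\in F$, then $gN_{n'}(L)$ misses $N_{n'}(L)$, so $d_Z(gL,L)>n+2$. Let $V$ be the side of $gw$ facing away from $w$. We show that $V\subset\Theta_s(n)$.

If not, then by \eqref{cover} we may translate by $C$ and assume that $V$ meets $O(x)$ for an $s$-exit $x$. Let $\omega$ be the candidate chosen for $x$. The open set $V$ meets the side of $\omega$ facing away from $w$. Since $gw$ is adjacent to $w$ and differs from $\omega$, it lies between $w$ and $\omega$. If $gw$ is black, then it is close to neither $w$ nor $\omega$, and this contradicts the observation. If $gw$ is white, then every line of $Z$ with both ends in $O(x)\subset\overline V$ lies in the closed half-space beyond $gL$. But one such line passes within $n+2$ of $L$, a contradiction.

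So $gw$ satisfies (a), and (3) holds. The construction is symmetric in the two colors, and the same argument proves (4).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\nonumsec{Interlude}

Here is what the second part needs from the first.

\begin{sum*}
Each direction $z$ has a convex $C$-invariant set $B_z\supset L$ that does not depend on $n$, $n'$, or $k$. Each basis element $s_i$ has a nested family of walls, with two orbits under a finite index subgroup of $F$. Seen from any member of this family, the adjacent members are thin.
\end{sum*}

The order of the choices matters. We first use the sets $B_z$ to obtain a constant $D$ that measures how quickly different directions separate. We then choose $n$, then $n'$, and finally $k$. The finite index subgroups come last. We have no bound on their indices, nor on the quasiconvexity constants of the pieces they define, and the gluing argument uses neither.

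%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\nonumsec{Geometry of the extensions}
\subsection{Quasiconvex flows}\label{secFlows}

For a direction $z$, let $\Lambda_z\subset X$ be the union of $B_z$ and its flows to all the fibers $Z_v$ for which the reduced word $v$ starts with $z$.

Every point of $B_z$ is uniformly near $L$ or near a segment from $co$ to $c\Sigma_z$, for some $c\in C$. By (T1) and (T2), we get:
\begin{enumerate}
\item[($*$)] for every $R$ there is a $b'$ such that $[x,\bar x]$ is $(z,b')$-flat for all $x\in N_R(B_z)$, where $\bar x$ is the projection of $x$ to $L$.
\end{enumerate}

\begin{lem}\label{qc}
$\Lambda_z$ is quasiconvex in $X$.
\end{lem}
\begin{proof}
We adapt Mitra's retraction \cite{Mit98}. It is enough to define a coarsely Lipschitz retraction from the union of the fibers onto $\Lambda_z$. On a fiber that meets $\Lambda_z$, use the nearest point projection in that fiber. The parts of $\Lambda_z$ in adjacent fibers are at Hausdorff distance at most $\kappa$, and quasi-isometries of hyperbolic spaces coarsely commute with projections to convex sets. So this part of the map is coarsely Lipschitz. On any other fiber, follow a tight section to $Z$ and then project to $B_z$.

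Two nearby points of the second kind are carried to points $x,y\in Z$ that lie in the flow of a ball of bounded radius in some $Z_v$, where $v$ does not start with $z$. We must bound the distance between their projections to $B_z$. If it is large, then a long subsegment of $[x,y]$ lies in $N_2(B_z)$. By ($*$), that subsegment contains a long segment $\sigma$ that is either uniformly near $L$ or $(z,b'')$-flat, for a uniform $b''$. Flows are convex, so there are sections over $[1,v]$ from the endpoints of $\sigma$ to the ball.

Suppose $\sigma$ is near $L$. Then $\sigma$ and the two sections are uniform quasigeodesics of $X$, so the midpoint of $\sigma$ is near a section. The sections move away from $Z$ at a definite rate, so the midpoint is near an endpoint of $\sigma$. This bounds the length of $\sigma$.

Suppose $\sigma$ is flat and long. Extend both sections over $[1,z^j]$, where $j$ is a fixed multiple of $j_0$ given by Lemma~\ref{shrink} for $\epsilon=1$. They are no farther apart in $Z_{z^j}$ than in $Z$. The path from $z^j$ through $1$ to $v$ is a geodesic. By flaring, the distance between the sections at least doubles every $j$ steps towards $v$. Since they end a bounded distance apart, the length of $\sigma$ is again bounded.
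\end{proof}

Fix $a\in F$ whose axis crosses $w$, and denote this axis by $\Lambda_*\subset Z$. It is quasiconvex in $X$. We treat $*$ as one more index alongside the directions.

\begin{lem}\label{separate}
There is a $D_0$ such that, for different indices $z$ and $u$, every geodesic of $X$ from $\Lambda_z$ to $\Lambda_u$ passes within $D_0$ of $L$.
\end{lem}
\begin{proof}
The two sets are quasiconvex and they meet, so the geodesic has a point uniformly near both. The projections of the two sets to $Q$ share only the vertex $1$. Hence this point is uniformly near a point $x\in Z$ that is uniformly near both $\Lambda_z\cap Z$ and $\Lambda_u\cap Z$. If $z$ and $u$ are directions, then ($*$) and Corollary~\ref{cross}(2) bound $d_Z(x,L)$. If $u=*$, then the flat segment $[x,\bar x]$ stays uniformly near the axis of $a$. Its length is bounded because $a$ is loxodromic on $Y_z$.
\end{proof}

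A point of $X$ is {\bf $\boldsymbol M$-attached} to a direction $z$ if some geodesic from it to $\Lambda_z$ stays at distance at least $M$ from $L$. Set $D=D_0+2\delta$. Quadrilaterals in $X$ are $2\delta$-slim, so we get:

\begin{cor}\label{through}
Let $M>D$ and let $x$ be $M$-attached to $z$. If $y$ is $M$-attached to another direction, or if $y\in\Lambda_*$, then every geodesic from $x$ to $y$ passes within $D$ of $L$.
\end{cor}

\begin{lem}\label{attached}
Given $M$, the following holds for all large $n$, every $n'$, and all $k$ large compared to these. If $gw$ is $z$-thin, then every point of $gL$ is $M$-attached to $z$.
\end{lem}
\begin{proof}
First, $d(gL,L)$ is as large as we like. If $g\in Fz^k$, this is because $k$ is large. If $g\in F$, it is because $d_Z(gL,L)>n$ and $Z$ is uniformly properly embedded in $X$.

Let $x\in gL$. In case (b), some geodesic from $x$ to $\Lambda_z$ stays within $n'$ plus a constant of the quasiconvex set $gL$. It is therefore far from $L$.

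In case (a), let $U$ be the side of $w$ with $gU\subset\Theta_z(n)$. We may fix in advance points $\xi_1,\xi_2\in U$ with different $\iota$-images. Change $g$ in its coset so that $go$ is uniformly near $x$. Then a geodesic from $\iota(g\xi_1)$ to $\iota(g\xi_2)$ passes uniformly near $x$. As $L$ is quasiconvex, one of its two halves stays at distance at least $d(x,L)$ minus a constant from $L$. Let that half end at $\iota(\xi)$, where $\xi\in\Theta_z(n)$. Let $y\in B_z$ be the point at time $n$ on the perpendicular ray from $L$ to $\xi$. The rest of that ray is at $d_Z$-distance at least $n$ from every point of $L$. By the Cannon--Thurston property, a ray of $X$ from $y$ to $\iota(\xi)$ is far from $L$. So a geodesic from $x$ to $y$ is far from $L$ as well.
\end{proof}

\subsection{A codimension-one subgroup}\label{secWall}

Set $Q_k=\langle s_1^k,\dots,s_r^k\rangle$ and $G_k=F\rtimes Q_k\le E$. A subgroup $H$ of a finitely generated group has {\bf codimension one} if it preserves a set of vertices of the Cayley graph such that the coboundary of the set is finite modulo $H$, while neither the set nor its complement is finite modulo $H$.

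\begin{thm}\label{wall}
For all large $k$, the group $G_k$ has a codimension-one subgroup that is quasiconvex in $E$.
\end{thm}
\begin{proof}
Fix $M>10D$. Choose $n$, then $n'$, and then any large $k$, so that Lemma~\ref{attached} applies and Proposition~\ref{treads} applies to every $s_i$. Let $F_i$ and $h_i$ be the resulting subgroup and element, and write $G=G_k$.
\medskip

{\it The subgroup.} A {\bf root} is a pair $(gC,U)$ with $g\in G$ and $U$ a side of $w$. It lies over the image of $g$ in $Q_k$, and its carrier is $gL$. Consider the nested family for $s_i$. Only finitely many members lie between two given ones, since their carriers $gL$ meet a fixed compact subset of $Z\cup Z_{s_i^k}$. So the family is the edge set of a tree $T_i$, on which $F_i$ acts with two orbits of edges. The oriented edges of $T_i$ are the roots $(gC,U)$ with $g\in F_i\cup F_ih_i$, where $(gC,U)$ points towards $gU$.

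A {\bf tread} is an element $P=[g,\tau]$ of the induced $G$-set $G\times_{F_i}V(T_i)$, for some $i$. Its roots are the $g$-translates of the oriented edges leaving the vertex $\tau$. It lies over the edge $g\cdot[1,s_i^k]$ of the Cayley tree of $Q_k$. Since $F_i$ contains $C$ and $h_iCh_i^{-1}$, we have:
\begin{enumerate}
\item[($**$)] a root over $v\in Q_k$ belongs to exactly one tread over each of the $2r$ edges at $v$.
\end{enumerate}
We label these treads by the directions of the edges.

The stabilizer of a vertex of $T_i$ is finitely generated, because $F_i$ and the edge stabilizers are. It has infinite index in $F$: if the root $(gC,U)$ leaves the vertex, then large powers of an element with both fixed points in $gU$ move the wall $gw$ into $gU$. This stabilizer acts cocompactly on the union of the carriers of the roots leaving the vertex. By tameness, and since there are finitely many orbits of treads, these unions are uniformly quasiconvex in $X$.

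Form the graph that joins each tread to its roots. Let $\mathcal W$ be the component of a root $x_0=(C,U)$, and let $H\le G$ be the stabilizer of $\mathcal W$. The whole graph is finite modulo $G$, so $\mathcal W$ is finite modulo $H$. Thus $H$ acts coboundedly on the union $\mathcal R\subset X$ of the carriers of the roots of $\mathcal W$.

\begin{claim}
Let $x_0,x_1,\dots,x_l$, with $l\ge1$, be the roots along a reduced path of $\mathcal W$ that leaves $x_0$ in the direction $z$. Every point on the carrier of $x_l$ is $M/2$-attached to $z$.
\end{claim}

We induct on $l$, for both choices of $U$ at once. By Proposition~\ref{treads}(3,4) and Lemma~\ref{attached}, the points on the carrier of $x_1$ are $M$-attached to $z$. Suppose $l\ge2$. By ($**$), the two parts of the path leave $x_1$ in different directions. Translate $x_1$ so that its carrier is $L$, apply the inductive hypothesis and Corollary~\ref{through}, and translate back. We find that every geodesic from $L$ to a point $y$ on the carrier of $x_l$ passes within $D$ of a point $y_1$ on the carrier of $x_1$. Take a shortest such geodesic. As $d(y_1,L)\ge M$, two geodesic segments at distance at least $M-D$ from $L$ join $y$ to $y_1$. A third, at distance at least $M$, joins $y_1$ to $\Lambda_z$. So $y$ is $(M-D-2\delta)$-attached to $z$, and the claim follows.

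In particular, $\mathcal W$ is a tree and the carriers of its roots are pairwise at least $M/2$ apart. By the claim and Corollary~\ref{through}, a geodesic between two carriers passes within $D$ of the carrier of every root between them. It is therefore covered by segments whose two endpoints are within $D$ of the carriers of one tread. So $\mathcal R$ is quasiconvex in $X$, and $H$ is quasiconvex in $E$. For the same reason, if $y\in\Lambda_*$ and $y'\in\mathcal R\setminus L$, then
\begin{equation}\label{deep}
d(y,y')\ \ge\ d(y,L)+M/2-2D\ >\ d(y,L).
\end{equation}

{\it The functions attached to roots and treads.} All functions below take values in $\mathbb Z/2$. Identify $F$ with $E/Q$. The action of $E$ on this set extends continuously to its action on $\partial F$. Fix a point $o'\in\Lambda_*\setminus FL$, and let $\chi_U$ be the indicator function of the set of $f\in F$ for which $fo'$ lies on the $U$ side of $L$. For a root $x=(gC,U)$, set $\chi_x=\chi_U\circ g^{-1}$. For a tread $P$, set
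\[ \chi_P=1+\sum_{x\text{ a root of }P}\chi_x. \]

We check that this sum is pointwise finite and that the support of $\chi_P$ is finite modulo the stabilizer of $P$. We may assume that $P$ is a vertex of $T_i$. Choose an $F_i$-equivariant map $\pi:F\to V(T_i)$. For an oriented edge $x=(gC,U)$, let $\chi'_x$ be the indicator function of the $\pi$-preimage of the half-tree into which $x$ points. Suppose $f_j\in F_i$ converge to a point of $gU$. Then the $f_j^{-1}$-images of the other side of $gw$ have diameters tending to $0$, so eventually they contain no side of any given wall. Hence $f_j$ eventually moves any given edge of $T_i$ into the half-tree. It follows that $\chi'_x$, like $\chi_x$, equals $1$ near $gU$ and $0$ near the other side of $gw$. Both functions are invariant under $gCg^{-1}$, so they differ on a set that is finite modulo $gCg^{-1}$. Finally, $1+\sum\chi'_x$ is the indicator function of $\pi^{-1}(P)$, which is finite modulo the stabilizer of $P$. This completes the check.
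\medskip

{\it The separating set.} Generate $G$ by $s_1^k,\dots,s_r^k$ and finitely many generators of $F$. Its Cayley graph consists of a copy of the Cayley graph of $F$ on each coset $Fv$, together with vertical edges from $fv$ to $fv'$ for adjacent $v,v'\in Q_k$. For a root $x=(gC,U)$ over $v$, the function $fv\mapsto\chi_x(f)$ changes value only along edges uniformly near $gC$. The roots of $\mathcal W$ have different cosets, so the formula
\[ \theta_v(f)+\theta_v(f')=\sum_{x\in\mathcal W\text{ over }v}\big(\chi_x(f)+\chi_x(f')\big) \]
has finitely many nonzero terms. It defines a function $\theta_v$ on $F$ up to a constant.

Let $v$ and $v'$ be adjacent. For a tread $P$ over $[v,v']$, the points $fv$ with $\chi_P(f)=1$ are uniformly near the roots of $P$. So the sum of $\chi_P$ over the treads of $\mathcal W$ lying over $[v,v']$ is pointwise finite. By ($**$), these treads partition the roots of $\mathcal W$ over $v$ and $v'$. Hence
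\[ \theta_v+\theta_{v'}=\sum_{P\in\mathcal W\text{ over }[v,v']}\chi_P \]
up to a constant. The Cayley graph of $Q_k$ is a tree, so we can choose the functions $\theta_v$ to make all these equations exact.

Define $\theta(fv)=\theta_v(f)$. The two displayed formulas express the coboundary of $\theta$ in terms of $\mathcal W$ alone. So the coboundary is $H$-invariant. It also lies in a bounded neighborhood, in the Cayley graph of $G$, of the cosets of the roots of $\mathcal W$. It is thus finite modulo $H$, and a subgroup $H_0\le H$ of index at most $2$ preserves $\theta$.

By \eqref{deep}, the axis of $a$ meets no carrier of $\mathcal W$ other than $L$, and both of its ends leave every neighborhood of $\mathcal R$. So $\theta(a^j)$ and $\theta(a^{-j})$ are eventually constant and different as $j\to\infty$, and neither level set of $\theta$ is finite modulo $H_0$. Therefore $H_0$ has codimension one.
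\end{proof}

\subsection{Virtual specialness}\label{secSpecial}

We use three results about a word-hyperbolic group $G$.
\begin{enumerate}
\item (Sageev \cite{Sag95,Sag97}) If $G$ has a quasiconvex codimension-one subgroup, then it acts cocompactly and with no global fixed point on a CAT(0) cube complex with quasiconvex hyperplane stabilizers.
\item (Groves--Manning \cite[Theorems~A and~D]{GM23}) In such an action, the cell stabilizers are quasiconvex. If they are virtually compact special, then so is $G$.
\item (Wise \cite[Theorem~13.3]{Wis21}) If $G$ splits as a finite graph of virtually compact special groups with quasiconvex edge groups, then $G$ is virtually compact special.
\end{enumerate}

\begin{thm}\label{special}
If $E=F\rtimes Q$ is tame, then $G_k$ is word-hyperbolic and virtually compact special for all large $k$.
\end{thm}
\begin{proof}
The group $G_k$ acts geometrically on the part of $X$ over a subtree of the Cayley tree of $Q$. That part inherits flaring, so $G_k$ is word-hyperbolic by the combination theorem \cite{BF92}. A subgroup of $G_k$ that is undistorted in $E$ is undistorted in $G_k$. So $G_k$ is tame and, by Theorem~\ref{wall}, it has a quasiconvex codimension-one subgroup. By (1) and (2), it acts cocompactly on a CAT(0) cube complex with quasiconvex cell stabilizers. These have infinite index, as there is no global fixed point. It remains to show that every quasiconvex subgroup $J\le G_k$ of infinite index is virtually compact special.

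The normal subgroup $F$ has full limit set in $\partial G_k$ and $J$ does not, so $J\cap F$ has infinite index in $F$. The group $J$ is word-hyperbolic, hence finitely presented, and it acts on the Cayley tree of $Q_k$. By Dunwoody's resolution \cite[Theorem~VI.4.4]{DD89}, it acts cocompactly on a tree that has finitely generated vertex and edge stabilizers and maps equivariantly to this Cayley tree. These stabilizers lie in $J\cap F$. So they are free, and they are quasiconvex by tameness. Now (3) applies to $J$.
\end{proof}

\begin{proof}[Proof of the Cubulation Theorem]
Replace the $\phi_i$ with a common large power. They then freely generate a convex cocompact subgroup of $\Out(F)$ whose extension is word-hyperbolic. This is due to Farb--Mosher \cite{FM02} for surfaces. For free groups it is due to Dowdall--Taylor \cite{DT18}, and convex cocompact means quasi-isometrically embedded in the free factor complex. In such an extension, all finitely generated infinite index subgroups of $F$ are quasiconvex, by \cite{DKL14} for surfaces and \cite{DT17,MR18} for free groups. So the extension is tame and Theorem~\ref{special} applies.
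\end{proof}

\subsection{Incoherence}\label{secInc}

We now drop the standing assumptions. An action of a nonabelian free group $Q$ on a group $F$ {\bf has a class} if there are a nonabelian subgroup $Q'\le Q$, a $Q'$-invariant finite index subgroup $F'\le F$, and a nonzero $Q'$-invariant homomorphism $F'\to\mathbb Z$. To show that an action has a class, we may replace $Q$ with a nonabelian subgroup. We may also replace $F$ with an invariant finite index subgroup, or with its quotient by an invariant normal subgroup.

\begin{prop}\label{class}
Let $F$ be a nontrivial free group of finite rank or the fundamental group of a closed hyperbolic surface. Every action of a nonabelian free group $Q$ on $F$ has a class.
\end{prop}
\begin{proof}
We may assume that $Q$ is finitely generated. If $Q\to\Out(F)$ is not injective, then its kernel is nonabelian and fixes every homomorphism $F\to\mathbb Z$. So assume that it is injective. Noncommuting elements of $Q$ are then independent.

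Suppose first that the Cubulation Theorem applies to two elements $s,t\in Q$. Then some $G=F\rtimes\langle s^k,t^k\rangle$ is word-hyperbolic and virtually compact special. Its cyclic subgroups have finite index subgroups that are virtual retracts \cite{HW08}. So there are a finite index subgroup $G'\le G$ and a homomorphism $G'\to\mathbb Z$ that is nonzero on $F'=F\cap G'$. Its restriction to $F'$ is invariant under $Q'=Q\cap G'$, and the action has a class.

Let $F$ be a surface group. Passing to finite index subgroups, we may assume that the surface is orientable and that $Q$ preserves the orientation. By Ivanov's theorem \cite{Iva92}, either $Q$ contains a pseudo-Anosov element or a finite index subgroup fixes the isotopy class of an essential simple closed curve. In the first case, apply the previous paragraph to this element and a conjugate that does not commute with it. In the second case, pass to a characteristic finite cover in which the lifts of the curve are nonseparating. A finite index subgroup of $Q$ fixes the homology class of one lift, and hence also its Poincar\'e dual.

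Let $F$ be free, and induct on its rank. In rank $1$, the map $Q\to\Out(F)$ cannot be injective. If a finite index subgroup of $Q$ fixes the conjugacy class of a nontrivial proper free factor, then we pass to the quotient of $F$ by the normal closure of that factor. This is a nontrivial free group of smaller rank. Otherwise, $Q$ contains a fully irreducible element, by Handel--Mosher \cite{HM20}. By Uyanik's theorem \cite{Uya15}, either $Q$ contains an atoroidal fully irreducible element, or it lies in the extended mapping class group of a compact surface with one boundary component and fundamental group $F$. In the first case, use this element and a conjugate as before. In the second case, pass to a characteristic finite cover that is orientable of genus at least $2$, and fill its boundary components with disks. The group $Q$ acts on the resulting closed surface group, and that case is done.
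\end{proof}

The next lemma is the argument of \cite{KW22,FV21}. We include it for completeness.

\begin{lem}\label{amalgam}
Let $F$ be a nonabelian free group of finite rank or the fundamental group of a closed hyperbolic surface. If an action of $Q$ on $F$ has a class, then $F\rtimes Q$ is incoherent.
\end{lem}
\begin{proof}
Passing to subgroups, assume that $Q$ is free on $s,t$ and preserves a nonzero $\psi:F\to\mathbb Z$. The kernel $A$ of $\psi$ is free of infinite rank. Extend $\psi$ to $F\rtimes\langle s\rangle$ by sending $s$ to a large integer. The extension is projectively close to the homomorphism with kernel $F$. By openness of the Bieri--Neumann--Strebel invariant \cite{BNS87}, its kernel $K_s$ is finitely generated. Define $K_t$ in the same way. Both $K_s$ and $K_t$ meet $F$ in $A$. By normal forms in
\[ F\rtimes Q=(F\rtimes\langle s\rangle)*_F(F\rtimes\langle t\rangle), \]
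they generate $K=K_s*_AK_t$. The Mayer--Vietoris sequence
\[ H_2(K;\mathbb Q)\to H_1(A;\mathbb Q)\to H_1(K_s;\mathbb Q)\oplus H_1(K_t;\mathbb Q) \]
shows that $H_2(K;\mathbb Q)$ has infinite dimension. So the finitely generated group $K$ is not finitely presented.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Extensions by free groups split, so $G$ contains $N\rtimes Q$ with $Q$ free of rank $2$. If $N$ is free or a closed surface group, then we are done by Proposition~\ref{class} and Lemma~\ref{amalgam}.

Suppose the conjugacy class of a subgroup $A\le N$ has a finite $Q$-orbit. The normalizer of $A$ in $N\rtimes Q$ then maps onto a finite index subgroup of $Q$. So, if $A$ is nonelementary and word-hyperbolic, we may replace $N$ with $A$ and $G$ with this normalizer. If $N$ is not free, then this applies to a one-ended factor of its Grushko decomposition. We may therefore assume that $N$ is one-ended and is not a closed surface group.

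If the canonical JSJ decomposition of $N$ has a quadratically hanging vertex, then we take $A$ to be its vertex group, which is nonabelian and free. Otherwise $\Out(N)$ is virtually abelian \cite{Lev05}. The kernel of $Q\to\Out(N)$ is then nonabelian, so the centralizer of $N$ contains a nonabelian free group. As $N$ has trivial center, $G$ contains $F_2\times F_2$, which is incoherent by Lemma~\ref{amalgam}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\nonumsec{Epilogue}

We end with three questions that our argument does not settle.

\begin{prob}
Let $\phi$ and $\psi$ be injective endomorphisms of a nonabelian free group of finite rank. Is the multiple ascending HNN extension that they define always incoherent?
\end{prob}

Our construction uses limit trees for both an automorphism and its inverse. In the nonsurjective case, Mutanguha's expanding relative immersions \cite{Mut21} are a natural substitute for one of the two trees.

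\begin{prob}
Is a finite graph of finitely generated free groups incoherent whenever it is infinite and has positive Euler characteristic?
\end{prob}

This includes the irreducible lattices in products of two trees, where there is no normal fiber to work with.

\begin{prob}
How large must the power in Theorem~\ref{special} be?
\end{prob}

The proof of Proposition~\ref{class} shows that any two independent pseudo-Anosov maps have powers whose lifts fix a common nonzero homology class in some finite cover. It gives no bound on the degree of that cover.

\end{document}
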